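\documentclass[reqno,12pt]{article}

\usepackage{a4wide,enumitem,mathrsfs,esint}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\SS}{\mathscr S}
\newcommand{\UU}{\mathscr U}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ut}{\overline U_\tau}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Partial regularity of minimizing movements\\ for the harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The harmonic map heat flow is a gradient flow in a metric space. Its weak solutions are not unique and may be discontinuous everywhere. It is proved that De Giorgi's minimizing movement scheme selects only partially regular solutions. In every dimension, for every closed simply connected target and all initial data of finite energy, each limit of the scheme solves the equation and is smooth outside a closed set of parabolic codimension two.

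The proof rests on a version of Struwe's monotonicity formula for the discrete solutions. It is also shown that the reverse approximation of minimal solutions, known for $C^1$ energies on Hilbert spaces, fails for this flow.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

When a gradient flow has several solutions with the same initial value, one would like to know which of them are distinguished by the variational structure. Flei{\ss}ner \cite{Fl} selects the fastest solution with a given range, and develops the theory of these \emph{minimal solutions} for generalized $\Lambda$-semiflows and gradient flows in metric spaces.

That notion arose from the question of which solutions are produced by De Giorgi's minimizing movement scheme \cite{DG}. Flei{\ss}ner and Savar\'e \cite{FS} proved that, for a $C^1$ energy on a Hilbert space which is quadratically bounded from below, every minimal solution is a limit of the scheme after a perturbation of the energy with vanishing Lipschitz constant. In finite dimension they proved this for every solution. In that setting, then, the scheme hardly discriminates between solutions.

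We study the same question for a classical gradient flow in a metric space with nonunique solutions, and find that there the scheme enforces regularity.

\paragraph{The harmonic map heat flow}
Let $\Omega\subset\R^n$ be bounded and open and let $N\subset\R^L$ be a closed submanifold with second fundamental form $A$. The gradient flow of the Dirichlet energy $\phi(w)=\frac12\int_\Omega|\nabla w|^2$ on maps $w:\Omega\to N$, with respect to the $L^2$ distance, is
\begin{equation}\label{eq:HF}
\partial_tu=\Delta u+A(u)(\nabla u,\nabla u).
\end{equation}
Weak solutions of finite energy are not unique \cite{Co,BCGS}. They need not be continuous anywhere, as the equilibria of Rivi\`ere \cite{Ri} show.

Partially regular solutions were constructed by Chen and Struwe \cite{CS}. They replace the constraint by a penalization and use the monotonicity formula of Struwe \cite{St} for the smooth penalized flows. Partial regularity is also known for weak solutions that are \emph{assumed} to satisfy a suitable stationarity condition or monotonicity inequality \cite{Fe,CLL,Mo}.

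\paragraph{Minimizing movements}
The construction that belongs to the theory of gradient flows in metric spaces \cite{DG,AGS} keeps the constraint and discretizes time:
\begin{equation}\label{eq:MM}
U_0=u_0,\qquad U_k\ \text{ minimizes }\ w\mapsto\phi(w)+\frac1{2\tau}\|w-U_{k-1}\|_{L^2}^2 .
\end{equation}
For harmonic maps it goes back to Kikuchi \cite{Ki} and to Bethuel, Coron, Ghidaglia and Soyeur \cite{BCGS}; see also \cite{HHK}. If $N$ is a sphere, \eqref{eq:HF} can be written in divergence form, and the limits as $\tau\downarrow0$ are therefore weak solutions. Nonpositively curved targets can be handled by convexity \cite{Ma}, and a regularity theory for them based on elliptic regularization is given in \cite{LSSW}.

To our knowledge it has remained open whether the limits of \eqref{eq:MM} are partially regular, even for $N=S^2$, and whether they solve \eqref{eq:HF} at all if the target has neither symmetry nor a curvature condition.

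\paragraph{Partial regularity}
Let $N$ be simply connected and $n\ge2$. We prove that for every $u_0$ of finite energy and every choice of minimizers in \eqref{eq:MM},
\begin{enumerate}
\item each limit of the scheme is a weak solution of \eqref{eq:HF},
\item it is smooth outside a closed set $\Sigma$ of locally finite $n$-dimensional parabolic Hausdorff measure, and the gradients of the discrete solutions converge locally uniformly outside $\Sigma$,
\item the limit energy measures satisfy a local energy inequality and Struwe's monotonicity formula (see Theorem \ref{thm:main}).
\end{enumerate}
So the interior theory of Chen and Struwe holds for De Giorgi's scheme. No assumption is made on the approximating sequence; in particular its energies are not required to converge to the energy of the limit.

\paragraph{Localization of minimality}
The natural way to a local energy inequality is to test the Euler equation of \eqref{eq:MM} with a multiple of $U_k-U_{k-1}$. This leaves an error of size $|\nabla U_k|^2|U_k-U_{k-1}|^2$. The dissipation does not control it where $\tau|\nabla U_k|^2$ is large, and the $U_k$ can be singular.

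We use minimality instead. Given a weight and a comparison map, we interpolate between $U_k$ and the comparison map across a thin layer around a level set of the weight, and average over the levels. The critical error then carries a small free parameter (Lemma \ref{le:local}). For a Gaussian weight and a \emph{dilation of the previous step} as comparison map, the first order terms cancel. This gives a monotonicity formula whose errors are summable down to a fixed multiple of the scale $\sqrt\tau$ (Proposition \ref{prop:mono}).

Several tools are borrowed. The projection onto $N$ is that of Hardt and Lin \cite{HL}. The estimates at scale $\sqrt\tau$ follow the theory of minimizing harmonic maps \cite{SU,HKL}. The way from monotonicity to partial regularity is modelled on \cite{Sc,St,CS}. For mean curvature flow, local dissipation inequalities have been derived from minimizing movements by other methods: by Laux and Otto \cite{LO} for thresholding, under an energy convergence assumption, and by De Gennaro and Stuvard \cite{DS} for the scheme of Almgren, Taylor and Wang.

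\paragraph{Further results}
The discrete solutions obey an $\eps$-regularity theorem with constants independent of $\tau$ (Theorem \ref{thm:eps}). The harmonic map heat flow into spheres has minimal solutions, in the sense of \cite{Fl}, which no Lipschitz-small perturbation of the scheme can reach (Example \ref{ex:Riv}).

\paragraph{Plan of the paper}
The main theorem is stated in Section \ref{sec:MM}. Section \ref{sec:step} deals with a single step of the scheme, and Section \ref{sec:mono} with monotonicity and $\eps$-regularity. We pass to the limit in Section \ref{sec:limit} and return to minimal solutions in Section \ref{sec:minimal}.

\section{Notation}

Throughout, $n\ge2$, $\Omega\subset\R^n$ is bounded and open, and $N\subset\R^L$ is a smooth compact submanifold without boundary, connected and simply connected. Constants $C$ depend only on $n$ and $N$ unless a subscript indicates otherwise.

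We write $\Pi$ for the nearest point projection onto $N$, defined near $N$, and $\pi_y$ for the orthogonal projection onto $T_yN$. The sign of $A$ is such that $\Delta w+A(w)(\nabla w,\nabla w)=\pi_w\Delta w$ for smooth maps $w$ into $N$. By Taylor's formula and compactness, for $y,y'\in N$ and $\theta\in[0,1]$,
\begin{equation}\label{eq:geom}
\begin{aligned}
|(I-\pi_y)(y-y')|&\le C|y-y'|^2,\\
\dist\big((1-\theta)y+\theta y',N\big)&\le C\theta(1-\theta)|y-y'|^2 .
\end{aligned}
\end{equation}
We set $e(w):=\frac12|\nabla w|^2$ and $\nabla w\,\xi:=\sum_i\xi_i\partial_iw$. The norm of $L^2(\Omega)$ is $\|\cdot\|$.

For $z=(x,t)$ let $Q_r(z):=B_r(x)\times(t-r^2,t+r^2)$. This is a ball for the parabolic distance $\max\{|x-x'|,|t-t'|^{1/2}\}$, and $\mathscr P^n$ is the $n$-dimensional Hausdorff measure for that distance. Space-time has parabolic dimension $n+2$.

We fix the Lipschitz cut-off function $\chi:=e^{-V}$, where
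\[
V(y):=\Big(\frac1{1-|y|}-2\Big)_+\quad\text{if }|y|<1,\qquad V(y):=+\infty\quad\text{if }|y|\ge1 .
\]
Thus $\chi=1$ on $B_{1/2}$, and $|\nabla V|\le(V+2)^2$ in $B_1$. Given a ball $B_R(x_0)$, a measure $\mu$ and $s>0$, we put
\begin{equation}\label{eq:Theta}
\Theta(\mu,s):=s^{1-n/2}\int\chi\Big(\frac{x-x_0}R\Big)\,e^{-|x-x_0|^2/4s}\,d\mu(x).
\end{equation}
For a map $w$ we abbreviate $\Theta(w,s):=\Theta(e(w)\,dx,s)$.

\section{Minimizing movements for harmonic maps}\label{sec:MM}

\subsection{Definition of the scheme}

Let $u_0\in H^1(\Omega;N)$, and endow
\[
\SS:=\{w\in H^1(\Omega;N)\ |\ w-u_0\in H^1_0(\Omega;\R^L)\}
\]
with the $L^2$ distance. The sublevels of $\phi$ in $\SS$ are compact, so the problems \eqref{eq:MM}, posed in $\SS$, have solutions. For any choice of these we write
\[
\delta_k:=U_k-U_{k-1},\qquad \Ut(t):=U_{\lceil t/\tau\rceil}\quad(t\ge0).
\]

\begin{definition}[\cite{DG}]
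A curve $u:[0,+\infty)\to\SS$ is a \textbf{generalized minimizing movement} starting from $u_0$ if, along some sequence $\tau\downarrow0$ and for some choice of minimizers, $\Ut(t)\to u(t)$ in $L^2$ for every $t\ge0$.
\end{definition}

Comparison of $U_k$ with $U_{k-1}$ gives
\begin{equation}\label{eq:energy}
\phi(U_k)+\sum_{i=1}^k\frac{\|\delta_i\|^2}{2\tau}\le\phi(u_0),\qquad
\|\Ut(t)-\Ut(t')\|^2\le2\phi(u_0)\,(|t-t'|+\tau).
\end{equation}
Hence generalized minimizing movements exist, and the convergence is uniform on bounded time intervals. The variations $\Pi(U_k+t\varphi)$ yield the Euler equation
\begin{equation}\label{eq:EL}
\Delta U_k+A(U_k)(\nabla U_k,\nabla U_k)=\tau^{-1}\pi_{U_k}\delta_k ,
\end{equation}
which may be tested with any $\varphi\in H^1_0\cap L^\infty$.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $u$ be a generalized minimizing movement starting from $u_0\in H^1(\Omega;N)$. There are Radon measures $\mu_t$ on $\Omega$, $t\ge0$, and a relatively closed set $\Sigma\subset\Omega\times(0,+\infty)$ with time slices $\Sigma_t$, such that the following holds along a subsequence of the time steps.
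\begin{enumerate}[label={(\arabic*)}]
\item\label{it:weak} $\partial_tu\in L^2(\Omega\times(0,+\infty))$, $\phi(u(t))\le\phi(u_0)$ for all $t$, and $u$ solves \eqref{eq:HF} in the sense of distributions.
\item\label{it:reg} Outside $\Sigma$ the map $u$ is smooth, and $\Ut\to u$, $\nabla\Ut\to\nabla u$ locally uniformly. For all $t>0$,
\[
\mathscr P^n\big(\Sigma\cap(\Omega\times(0,t))\big)\le Ct\,\phi(u_0),\qquad \mathscr H^{n-2}(\Sigma_t)\le C\phi(u_0).
\]
\item\label{it:lei} The measures $e(\Ut(t))\,dx$ converge weakly to $\mu_t$ for every $t\ge0$. We have $\mu_0=e(u_0)\,dx$, and for $t>0$ the measure $\mu_t-e(u(t))\,dx$ is nonnegative and concentrated on $\Sigma_t$. For $\zeta\in C^1_c(\Omega)$ and $0\le t_1<t_2$,
\[
\int\zeta^2\,d\mu_{t_2}+\frac14\int_{t_1}^{t_2}\!\!\int\zeta^2|\partial_tu|^2\,dx\,dt
\le\int\zeta^2\,d\mu_{t_1}+8\int_{t_1}^{t_2}\!\!\int|\nabla\zeta|^2\,d\mu_t\,dt .
\]
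\item\label{it:mono} If $B_{2R}(x_0)\subset\Omega$, $0\le t_1<t_2$, $s>0$ and $4(s+t_2-t_1)<R^2$, then
\[
\Theta(\mu_{t_2},s)\le\Theta(\mu_{t_1},s+t_2-t_1)+CR^{-n}(t_2-t_1)\,\phi(u_0).
\]
\end{enumerate}
\end{theorem}

\begin{remark}\upshape
Simple connectivity enters only through Lemma \ref{le:proj}. We do not know whether the theorem holds for every closed target. Nothing is claimed about regularity at $\partial\Omega$ or about uniqueness of the limit.
\end{remark}

\section{A single step of the scheme}\label{sec:step}

Let $O\subset\R^n$ be bounded and open and let $u^-:O\to N$ be measurable. We call $u\in H^1(O;N)$ a \textbf{$\tau$-step from $u^-$} if it minimizes
\[
w\mapsto\int_O\Big(e(w)+\frac{|w-u^-|^2}{2\tau}\Big)
\]
among the maps in $H^1(O;N)$ which agree with $u$ outside a compact subset of $O$. This property passes to open subsets, and $x\mapsto u(rx)$ is a $\tau/r^2$-step from $u^-(r\,\cdot)$. Every $U_k$ with $k\ge1$ is a $\tau$-step from $U_{k-1}$. As in \eqref{eq:EL}, every $\tau$-step satisfies
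\begin{equation}\label{eq:lap}
|\Delta u|\le C(|\nabla u|^2+\tau^{-1}).
\end{equation}

\subsection{Projection onto the target}

We use the following result of Hardt and Lin \cite[Lemma 6.1]{HL}. Since $N$ is connected and simply connected, there are a compact Lipschitz polyhedron $X\subset\R^L\setminus N$ of dimension at most $L-3$ and a locally Lipschitz retraction $P:\R^L\setminus X\to N$ with $\nabla P\in L^2_{\rm loc}(\R^L)$. For the unit sphere in $\R^L$, $L\ge3$, one may take $P(y)=y/|y|$.

We need their averaging argument in a form that loses nothing near $N$.

\begin{lemma}\label{le:proj}
Let $z\in H^1(O;\R^L)$ take values in the convex hull of $N$, with $z\in N$ a.e.\ outside a compact subset of $O$. Then there is $\hat z\in H^1(O;N)$ such that
\[
|\hat z-z|\le C\dist(z,N)\quad\text{a.e.},\qquad
\int_O|\nabla\hat z|^2\le\int_O\big(1+C\dist(z,N)\big)|\nabla z|^2 .
\]
\end{lemma}

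\begin{proof}
Let $N_r:=\{\dist(\cdot,N)\le r\}$. Fix $r>0$ such that $\Pi$ is smooth and $P$ is Lipschitz near $N_{3r}$. Fix a smooth $\xi:\R^L\to[0,1]$ with $\xi=0$ on $N_r$ and $\xi=1$ outside $N_{2r}$. For $a\in\R^L$ with $|a|<r$ put
\[
p_a(y):=P\big(\xi(y)(y+a)+(1-\xi(y))\Pi(y)\big).
\]
On $N_r$ we have $p_a=\Pi$, whose differential has operator norm at most $1+C\dist(y,N)$. On $N_{2r}$ the maps $p_a$ are uniformly Lipschitz, and elsewhere $p_a(y)=P(y+a)$. Moreover $|p_a(y)-y|\le C\dist(y,N)$ on the convex hull of $N$.

Let $O'\Subset O$ be open and contain the compact set in the statement, and let $z_m\to z$ in $H^1(O')$ be mollifications of $z$. For each line $\ell$, the set $X-z_m(\ell\cap O')$ is Lebesgue negligible in $\R^L$. By Fubini's theorem, for a.e.\ $a$ the map $p_a\circ z_m$ is therefore locally Lipschitz on almost every line parallel to a coordinate axis, and the chain rule for $P(z_m+a)$ holds a.e. Since $\nabla P\in L^2_{\rm loc}$,
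\[
\fint_{|a|<r}\int_{O'}|\nabla(p_a\circ z_m)|^2\,dx\,da\le\int_{O'}\big(1+C\dist(z_m,N)\big)|\nabla z_m|^2 .
\]
Choose $a_m$ for which the inner integral does not exceed the average, and let $\hat z$ be a weak limit point of $p_{a_m}\circ z_m$ in $H^1(O')$. Both asserted inequalities hold in $O'$. In particular $\hat z=z$ near $\partial O'$, and we extend $\hat z$ by $z$.
\end{proof}

\subsection{Localized minimality}

\begin{lemma}\label{le:local}
Let $u$ be a $\tau$-step from $u^-$ in $O$, let $w\in H^1(O;N)$, and put $d:=w-u$. Let $\eta=\zeta^2$, where $\zeta$ is Lipschitz with compact support in $O$. Then for every $\kappa\in(0,1]$,
\begin{equation}\label{eq:local}
\begin{aligned}
\int\eta\Big(e(u)-e(w)&+\frac{|d|^2}{2\tau}+\frac\kappa{24}|\nabla d|^2\Big)
\le\int d\cdot\Big(\eta\,\frac{w-u^-}\tau+\nabla w\,\nabla\eta\Big)\\
&+\frac C\kappa\int|d|^2|\nabla\zeta|^2+C\kappa\int\eta|d|^2\Big(e(u)+e(w)+\frac1\tau\Big).
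\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta:O\to[0,1]$ be Lipschitz with compact support, and let $z:=u+\theta d$. By \eqref{eq:geom}, $\dist(z,N)\le C\theta(1-\theta)|d|^2$. So the map $\hat z$ of Lemma \ref{le:proj} agrees with $u$ where $\theta=0$ and is an admissible competitor.

From $\nabla z=(1-\theta)\nabla u+\theta\nabla w+d\otimes\nabla\theta$ we obtain
\begin{align*}
e(z)={}&(1-\theta)e(u)+\theta e(w)-\tfrac12\theta(1-\theta)|\nabla d|^2\\
&+d\cdot\big(\nabla w-(1-\theta)\nabla d\big)\nabla\theta+\tfrac12|d|^2|\nabla\theta|^2 .
\end{align*}
By convexity and the boundedness of $N$,
\[
|\hat z-u^-|^2-|u-u^-|^2\le\theta\big(2d\cdot(w-u^-)-|d|^2\big)+C\theta(1-\theta)|d|^2 .
\]
The minimality of $u$, Lemma \ref{le:proj} and $|d|\le C$ now give
\begin{equation}\label{eq:theta}
\begin{aligned}
\int\theta\Big(e(u)&-e(w)+\frac{|d|^2}{2\tau}-\frac{d\cdot(w-u^-)}\tau\Big)+\frac12\int\theta(1-\theta)|\nabla d|^2\\
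\le{}&\int d\cdot\nabla w\,\nabla\theta+\int|d||\nabla d||\nabla\theta|+C\int|d|^2|\nabla\theta|^2\\
&+C\int\theta(1-\theta)|d|^2\Big(e(u)+e(w)+\frac1\tau\Big).
\end{aligned}
\end{equation}

We apply this to
\[
\theta_l:=\min\Big\{1,\frac1\kappa\Big(1-\frac l\eta\Big)_+\Big\},\qquad l>0,
\]
with $\theta_l:=0$ where $\eta=0$. The gradient of $\theta_l$ equals $l\,\nabla\eta/(\kappa\eta^2)$ where $1-\kappa<l/\eta<1$ and vanishes a.e.\ elsewhere. Put $c:=1-\kappa/2\in[\frac12,1]$. Integration over $l\in(0,+\infty)$ gives, at a.e.\ point,
\begin{gather*}
\int\theta_l\,dl=c\,\eta,\qquad \int\nabla\theta_l\,dl=c\,\nabla\eta,\qquad \int|\nabla\theta_l|\,dl=c\,|\nabla\eta|,\\
\int\theta_l(1-\theta_l)\,dl=\frac\kappa6\,\eta,\qquad \int|\nabla\theta_l|^2\,dl\le\frac4\kappa|\nabla\zeta|^2 .
\end{gather*}
Integrate \eqref{eq:theta} in $l$ and divide by $c$. The claim follows from
$|d||\nabla d||\nabla\eta|\le\frac\kappa{24}\eta|\nabla d|^2+\frac{24}\kappa|d|^2|\nabla\zeta|^2$.
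\end{proof}

\subsection{Estimates at the scale \texorpdfstring{$\sqrt\tau$}{sqrt(tau)}}

On balls of radius $\sqrt\tau$ a $\tau$-step behaves like a minimizing harmonic map. The next lemma adapts the arguments of \cite{SU,HKL}.

\begin{lemma}\label{le:micro}
There is $\gamma=\gamma(n,N)\in(0,1]$ with the following property. Let $u$ be a $\tau'$-step in $B_{4\sqrt\tau}$, where $\tau'\ge\tau/2$.
\begin{enumerate}[label={(\alph*)}]
\item\label{it:a} $\int_{B_{2\sqrt\tau}}e(u)\le C\tau^{n/2-1}$.
\item\label{it:b} For each $\sigma>0$ there is $\eps(\sigma)>0$, depending only on $\sigma,n,N$, such that if $\int_{B_{2\sqrt\tau}}e(u)\le\eps(\sigma)\tau^{n/2-1}$, then $u$ is $C^1$ in $B_{\sqrt\tau}$ and $\sqrt\tau\,|\nabla u|\le\sigma$ there.
\item\label{it:c} For every $\lambda\ge1$,
\[
\int_{B_{\sqrt\tau}}\Big(e(u)-\frac\lambda\tau\Big)_+\le C\lambda^{-\gamma}\int_{B_{2\sqrt\tau}}e(u).
\]
\end{enumerate}
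\end{lemma}

\begin{proof}
By scaling we may assume $\tau=1$.

\ref{it:a}. Consider any ball $B_r\subset B_4$, the mean $\bar u$ of $u$ over it, and concentric balls with radii $r/2\le\rho<t<r$. Let $\theta$ be a cut-off function with compact support in $B_t$, equal to $1$ on $B_\rho$, with $|\nabla\theta|\le2/(t-\rho)$. Apply Lemma \ref{le:proj} in $B_t$ to $z=u+\theta(\bar u-u)$ and compare $u$ with $\hat z$. Since $N$ is bounded,
\[
\int_{B_\rho}|\nabla u|^2\le C\int_{B_t\setminus B_\rho}|\nabla u|^2+\frac C{(t-\rho)^2}\int_{B_r}|u-\bar u|^2+Cr^n .
\]
Hole filling and the iteration lemma \cite[Ch.~V, Lemma 3.1]{Gi} give
\[
\fint_{B_{r/2}}|\nabla u|^2\le Cr^{-2}\fint_{B_r}|u-\bar u|^2+C ,
\]
which contains \ref{it:a}. By the Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Ch.~V, Prop.~1.1]{Gi}, there is $\gamma\in(0,1]$ such that, for all these balls,
\begin{equation}\label{eq:RH}
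\Big(\fint_{B_{r/2}}|\nabla u|^{2+2\gamma}\Big)^{1/(1+\gamma)}\le C\fint_{B_r}|\nabla u|^2+C .
\end{equation}

\ref{it:b}. Fix a centre in $B_{3/2}$. For $r\le\frac12$ let $\Psi(r):=r^2+r^2\fint_{B_r}|\nabla u|^2$, and let $H$ be the harmonic function in $B_{r/2}$ with the boundary values of $u$. Put $p:=(1+\gamma)/\gamma\ge2$. Since $|u-H|\le C$, Poincar\'e's inequality gives $\fint_{B_{r/2}}|u-H|^p\le C\Psi(r)$. By \eqref{eq:lap}, H\"older's inequality and \eqref{eq:RH},
\begin{equation}\label{eq:harm}
\fint_{B_{r/2}}|\nabla(u-H)|^2\le C\fint_{B_{r/2}}(|\nabla u|^2+1)|u-H|\le Cr^{-2}\Psi(r)^{1+1/p}.
\end{equation}
Consequently
\[
\Psi(\vartheta r)\le C\big(\vartheta^2+\vartheta^{2-n}\Psi(r)^{1/p}\big)\Psi(r)\qquad(0<\vartheta\le\tfrac14).
\]
Let $b:=(2p+1)/(p+1)<2$ and fix $\vartheta$ with $C\vartheta^2\le\vartheta^b/2$. Then $\Psi(\vartheta r)\le\vartheta^b\Psi(r)$ whenever $\Psi(r)$ is below a threshold depending on $n$ and $N$. This happens at a fixed small radius, for all centres, if $\int_{B_2}e(u)$ is small enough. Iteration yields $\Psi(r)\le Cr^b$, so the right-hand side of \eqref{eq:harm} is at most $Cr^{1/p}$.

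The interior estimates for $\nabla H$ now give, for $\rho\le r$,
\[
\int_{B_\rho}|\nabla u-(\nabla u)_{B_\rho}|^2\le C\Big(\frac\rho r\Big)^{n+2}\int_{B_r}|\nabla u-(\nabla u)_{B_r}|^2+Cr^{n+1/p}.
\]
By Campanato's iteration and criterion \cite[Ch.~III]{Gi}, $\nabla u$ is bounded by $C$ in $C^{1/(2p)}(B_{5/4})$. Interpolation with the small $L^2$ norm proves \ref{it:b}.

\ref{it:c}. If $\int_{B_2}e(u)\le\eps(1)$, the left-hand side vanishes by \ref{it:b}. Otherwise, by \eqref{eq:RH} and \ref{it:a}, it is at most
\[
\lambda^{-\gamma}\int_{B_1}e(u)^{1+\gamma}\le C\lambda^{-\gamma}\le C\eps(1)^{-1}\lambda^{-\gamma}\int_{B_2}e(u).\qedhere
\]
\end{proof}

Statement \ref{it:c} controls the last term of \eqref{eq:local} through the pointwise inequality
\begin{equation}\label{eq:split}
|d|^2e\le\frac\lambda\tau|d|^2+C\Big(e-\frac\lambda\tau\Big)_+\qquad(e=e(u)\text{ or }e(w)).
\end{equation}
From now on $\beta:=\gamma/20$. For $h\in(0,1)$ we shall use the parameters
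\begin{equation}\label{eq:par}
\kappa:=h^{1-9\beta},\qquad\lambda:=h^{-1+10\beta},\qquad\text{so that}\qquad
\kappa\lambda=h^\beta,\qquad\kappa\lambda^{-\gamma}\le h^{1+\beta}.
\end{equation}

\section{Monotonicity and \texorpdfstring{$\eps$}{epsilon}-regularity for discrete solutions}\label{sec:mono}

\subsection{The monotonicity formula}

\begin{proposition}\label{prop:mono}
There is $h_*=h_*(n,N)\in(0,\frac12]$ such that the following holds. Let $k\ge2$, $B_{2R}(x_0)\subset\Omega$, $4s\le R^2$ and $h:=\tau/s\le h_*$. Then
\begin{align*}
\Theta(U_k,s)+s^{-n/2}\int_{B_{\sqrt s}(x_0)}|\delta_k|^2
\le{}&(1+Ch^{1+\beta})\,\Theta(U_{k-1},se^h)\\
&+\frac{C\tau}{R^n}\int_{B_{2R}(x_0)}e(U_{k-1})+Ch^{n+1}.
\end{align*}
\end{proposition}

\begin{proof}
The statement is invariant under translation and parabolic scaling. So we assume $x_0=0$, $s=1$, $\tau=h$ and $R\ge2$. In $O:=B_{3R/2}$ we consider
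\[
u:=U_k,\qquad u^-:=U_{k-1},\qquad w(x):=u^-(e^{h/2}x),\qquad d:=w-u .
\]
As $k\ge2$, the map $w$ is an $he^{-h}$-step. For small $h$, Lemma \ref{le:micro} thus applies to both $u$ and $w$ on every ball $B_{4\sqrt h}(x)$ with $x\in B_R$. Let
\[
W(x):=\frac{|x|^2}4+V\Big(\frac xR\Big),\qquad\eta:=e^{-W},\qquad\omega:=1+W,
\]
and write
\begin{gather*}
E_u:=\int\eta\,e(u),\qquad E_w:=\int\eta\,e(w),\qquad \mathsf E:=R^{-n}\int_{B_{2R}}e(u^-),\\
D_0:=\int\eta|d|^2,\qquad D_1:=\int\eta|\nabla d|^2 .
\end{gather*}
Let $\kappa,\lambda$ be as in \eqref{eq:par}.

\medskip\noindent\emph{Step 1: the weight.}
The function $\eta$ is radially nonincreasing, $\sqrt\eta$ is Lipschitz, and in $B_R$ we have $|x|\le C\omega$ and $|\nabla W|\le C\omega^2$. Put $G:=\{x\in B_R\ |\ \omega(x)\le h^{-\beta}\}$. On $B_R\setminus G$,
\[
\omega^8\eta\le Ce^{-3W/4}\le C\exp(-h^{-\beta}/2)\,e^{-|x|^2/16}.
\]
By Lemma \ref{le:micro}\ref{it:a}, $\int_{B_R}e^{-|x|^2/16}(1+e(u)+e(w))\le C/h$. Since $|d|\le C$ and $|\nabla d|^2\le4e(u)+4e(w)$, it follows that
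\begin{equation}\label{eq:far}
\int_{B_R\setminus G}\omega^8\eta\,\big(|d|^2+|\nabla d|^2+e(u)+e(w)\big)\le Ch^{n+2}.
\end{equation}

The function $1/\omega$, extended by $0$, has Lipschitz constant at most $C$. For $x\in G$ and small $h$ we therefore have $\omega\le2h^{-\beta}$ on $B_{2\sqrt h}(x)$. So the oscillation of $W$ on this ball is at most $Ch^{1/2-2\beta}\le C$. Cover $G$ by balls $B_{\sqrt h}(x_i)$, $x_i\in G$, whose doubles have bounded overlap. Lemma \ref{le:micro}\ref{it:c} and \eqref{eq:far} give
\begin{equation}\label{eq:tail}
\int\eta\Big[\Big(e(u)-\frac\lambda h\Big)_++\Big(e(w)-\frac\lambda h\Big)_+\Big]\le C\lambda^{-\gamma}(E_u+E_w)+Ch^{n+2}.
\end{equation}

\medskip\noindent\emph{Step 2: comparison with the dilated step.}
Write $Zf(x):=\nabla f(x)\,x$. Since $\nabla\eta=-\eta\big(\frac x2+R^{-1}\nabla V(x/R)\big)$, Lemma \ref{le:local} reads
\begin{equation}\label{eq:four}
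E_u+\frac{D_0}{2h}+\frac\kappa{24}D_1\le E_w+I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&:=\int\eta\,d\cdot\Big(\frac{w-u^-}h-\frac12Zw\Big),&
I_2&:=-\frac1R\int\eta\,d\cdot\nabla w\,\nabla V\Big(\frac xR\Big),\\
I_3&:=\frac C\kappa\int\eta|\nabla W|^2|d|^2,&
I_4&:=C\kappa\int\eta|d|^2\Big(e(u)+e(w)+\frac1h\Big).
\end{align*}

The two terms in $I_1$ cancel to first order. Indeed $u^-(x)=w(e^{-h/2}x)$, so
\begin{equation}\label{eq:dil}
w(x)-u^-(x)=\int_0^{h/2}(Zw)(e^{-t}x)\,dt .
\end{equation}
With $\varphi:=\eta d$ and $F(t):=\int\varphi(x)\cdot(Zw)(e^{-t}x)\,dx$, this means
\[
I_1=\frac1h\int_0^{h/2}\big(F(t)-F(0)\big)\,dt .
\]
Substituting $x=e^ty$, differentiating the $H^1$ function $\varphi$ and substituting back, we find
\[
F'(t)=\int(n\varphi+Z\varphi)(x)\cdot(Zw)(e^{-t}x)\,dx .
\]
The integrand is bounded by $C\eta\,\omega^4(|d|+|\nabla d|)\,|\nabla w|(e^{-t}x)$. As $\eta$ is radially nonincreasing, $\int\eta(x)|\nabla w|^2(e^{-t}x)\,dx\le CE_w$ for $0\le t\le h/2$. By the Cauchy--Schwarz inequality, \eqref{eq:far} and Young's inequality,
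\begin{align*}
|I_1|&\le Ch\,\big(h^{-8\beta}(D_0+D_1)+Ch^{n+2}\big)^{1/2}E_w^{1/2}\\
&\le\frac\kappa{24}(D_0+D_1)+Ch^{1+\beta}E_w+Ch^{n+1}.
\end{align*}
Here we used $h^{2-8\beta}/\kappa=h^{1+\beta}$.

Next, $\eta\,|\nabla V(x/R)|^2\le Ce^{-R^2/16}\le CR^{-n}$, because $\nabla V=0$ in $B_{1/2}$ and $e^{-V}|\nabla V|^2$ is bounded. Hence
\[
|I_2|\le\frac{D_0}{16h}+Ch\,\mathsf E .
\]
From \eqref{eq:far} we get
\[
I_3\le C\kappa^{-1}\big(h^{-4\beta}D_0+h^{n+2}\big)\le Ch^{5\beta}\,\frac{D_0}h+Ch^{n+1}.
\]
Finally, \eqref{eq:split}, \eqref{eq:tail} and \eqref{eq:par} give
\[
I_4\le Ch^\beta\,\frac{D_0}h+Ch^{1+\beta}(E_u+E_w)+Ch^{n+1}.
\]
For small $h$, inequality \eqref{eq:four} therefore implies
\begin{equation}\label{eq:almost}
E_u+\frac{D_0}{4h}\le(1+Ch^{1+\beta})E_w+Ch\,\mathsf E+Ch^{n+1}.
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
We have $E_u=\Theta(u,1)$, and a change of variables gives
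\[
E_w=(e^h)^{1-n/2}\int\chi\Big(\frac{e^{-h/2}y}R\Big)\exp\Big(-\frac{|y|^2}{4e^h}\Big)e(u^-)\,dy .
\]
The difference $\chi(e^{-h/2}y/R)-\chi(y/R)$ is at most $Ch$, and it vanishes unless $R/2\le|y|\le2R$. On that annulus the Gaussian is at most $e^{-R^2/32}\le CR^{-n}$. So
\[
E_w\le\Theta(u^-,e^h)+Ch\,\mathsf E .
\]
Since $\eta\ge e^{-1/4}$ on $B_1$, \eqref{eq:dil} also yields
\[
\int_{B_1}|u-u^-|^2\le2\int_{B_1}|d|^2+2\int_{B_1}|w-u^-|^2\le CD_0+Ch^2E_w .
\]
For small $h$ we have $CD_0\le D_0/(4h)$. The last two displays and \eqref{eq:almost} prove the proposition.
\end{proof}

The errors can be summed. Given $s$ with $h=\tau/s\le h_*$, define $s_0:=s$ and $s_{i+1}:=s_i\exp(\tau/s_i)$. Then
\begin{equation}\label{eq:sj}
s+j\tau\le s_j\le s+(1+h)j\tau .
\end{equation}
In particular $\sum_{i\ge0}(\tau/s_i)^{1+a}\le C_ah^a$ for every $a>0$. Iteration of Proposition \ref{prop:mono} gives the following.

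\begin{corollary}\label{cor:mono}
If $B_{2R}(x_0)\subset\Omega$, $h=\tau/s\le h_*$, $1\le j\le k-1$ and $4s_j\le R^2$, then
\begin{multline*}
\Theta(U_k,s)+s^{-n/2}\int_{B_{\sqrt s}(x_0)}|\delta_k|^2\\
\le e^{Ch^\beta}\Big(\Theta(U_{k-j},s_j)+\frac{C\tau}{R^n}\sum_{i=k-j}^{k-1}\int_{B_{2R}(x_0)}e(U_i)+Ch^n\Big).
\end{multline*}
\end{corollary}

\subsection{Uniform \texorpdfstring{$\eps$}{epsilon}-regularity}

We need an interior estimate for the implicit Euler discretization of the heat equation. The $C^{1/2}$ seminorm is denoted by $[\,\cdot\,]_{1/2}$.

\begin{lemma}\label{le:linear}
Let $\tau\le1$ and let $w_k:B_2\to\R^L$, $k\le0$, be bounded by $K$. Suppose that, whenever $k\tau\in[-4,0]$,
\[
\frac{w_k-w_{k-1}}\tau-\Delta w_k=f_k,\qquad|\nabla w_k|+|f_k|\le K\qquad\text{in }B_2 .
\]
Then $[\nabla w_k]_{1/2,B_1}\le CK$ for $k\tau\in[-1,0]$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, let $\xi(t):=\min\{1,(t+2)_+\}$, and put $\tilde w_k:=\xi(k\tau)\psi w_k$. These functions solve the same equation in $\R^n$ with right-hand sides $\tilde f_k$, where $|\tilde f_k|\le CK$, and $\tilde w_k=\tilde f_k=0$ for $k\tau\le-2$. Hence
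\[
\tilde w_k=\tau\!\!\sum_{1\le j\le3/\tau}\!\!(1-\tau\Delta)^{-j}\tilde f_{k-j+1},\qquad
(1-\tau\Delta)^{-j}=\frac1{\Gamma(j)}\int_0^\infty t^{j-1}e^{-t}e^{t\tau\Delta}\,dt .
\]
The heat semigroup satisfies $[\nabla e^{t\Delta}f]_{1/2}\le Ct^{-3/4}\|f\|_\infty$, and $\Gamma(j-\frac34)/\Gamma(j)\le Cj^{-3/4}$. So $[\nabla\tilde w_k]_{1/2}\le CK\tau\sum_{j\le3/\tau}(j\tau)^{-3/4}\le CK$.
\end{proof}

\begin{theorem}\label{thm:eps}
There is $\eps_0=\eps_0(n,N)>0$ with the following property. Let $z_0=(x_0,t_0)$, $Q_{10r}(z_0)\subset\Omega\times(0,+\infty)$, $\tau\le\eps_0r^2$ and
\[
\int_{Q_{10r}(z_0)}e(\Ut)\,dx\,dt\le\eps_0r^n .
\]
Then, for $|t-t_0|<(r/8)^2$,
\[
r\sup_{B_{r/8}(x_0)}|\nabla\Ut(t)|+r^{3/2}\,[\nabla\Ut(t)]_{1/2,B_{r/8}(x_0)}\le C .
\]
\end{theorem}

\begin{proof}
We assume $r=1$ and write $Q_\rho:=Q_\rho(z_0)$. A small $\sigma>0$ will be fixed in Step 3, and $\eps_0\le\sigma^{2n}$ will be small depending on $\sigma$.

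\medskip\noindent\emph{Step 1: small energy at all scales.}
Let $(x,k\tau)\in Q_2$ and $\tau/h_*\le s\le1$. There is $j$ with $1\le j\tau\le2$ and $\int_{B_{10}(x_0)}e(U_{k-j})\le2\eps_0$. By \eqref{eq:sj}, $1\le s_j\le4$. Corollary \ref{cor:mono}, with centre $x$ and $R=4$, gives
\begin{equation}\label{eq:morrey}
s^{1-n/2}\int_{B_{\sqrt s}(x)}e(U_k)+s^{-n/2}\int_{B_{\sqrt s}(x)}|\delta_k|^2\le C\big(\eps_0+(\tau/s)^n\big).
\end{equation}

\medskip\noindent\emph{Step 2: the smallest scale.}
Take $s=\tau/h$ in \eqref{eq:morrey}, with $\eps_0\le h\le\min\{h_*,\frac14\}$. Then
\[
\tau^{1-n/2}\int_{B_{2\sqrt\tau}(x)}e(U_k)+\fint_{B_{\sqrt\tau}(x)}|\delta_k|^2\le Ch^{-n/2}(\eps_0+h^n).
\]
Choose first $h$ and then $\eps_0$ so that the right-hand side is at most $\min\{\eps(\sigma),\sigma^2\}$. By Lemma \ref{le:micro}\ref{it:b}, $\sqrt\tau\,|\nabla U_k|\le\sigma$ on $B_{\sqrt\tau}(x)$. If $(x,k\tau)\in Q_{3/2}$, the same is true of $U_{k-1}$, and so $|\delta_k(x)|\le3\sigma$. Thus
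\[
q_k(x):=|\nabla U_k(x)|+\frac{|\delta_k(x)|}{\sqrt\tau}
\]
is continuous in $x$ and satisfies
\begin{equation}\label{eq:q}
\sqrt\tau\,q_k(x)\le4\sigma\qquad\text{for }(x,k\tau)\in Q_{3/2}.
\end{equation}
By \eqref{eq:EL} and \eqref{eq:geom}, we have there
\begin{equation}\label{eq:heat}
\frac{\delta_k}\tau-\Delta U_k=f_k,\qquad|f_k|\le Cq_k^2 .
\end{equation}

\medskip\noindent\emph{Step 3: a bound independent of $\tau$.}
Let $D(x,k):=1-\max\{|x-x_0|,|k\tau-t_0|^{1/2}\}$. We claim that $D(x,k)\,q_k(x)\le4$ for $(x,k\tau)\in\overline Q_1$.

Suppose not. Let $(x_1,k_1)$ be a maximum point of $Dq$, and put $\rho:=1/q_{k_1}(x_1)$, so that $\rho<D(x_1,k_1)/4$. Within parabolic distance $2\rho$ of $(x_1,k_1\tau)$ we have $D\ge D(x_1,k_1)/2$, hence $q\le2/\rho$. Translate $(x_1,k_1)$ to $(0,0)$ and rescale parabolically by $\rho$, keeping the notation. The new time step $\tau'=\tau/\rho^2$ is at most $16\sigma^2$ by \eqref{eq:q}, and
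\[
q_0(0)=1,\qquad q_k\le2\ \text{ in }B_2\quad\text{for }k\tau'\in[-4,0].
\]
By \eqref{eq:heat} and Lemma \ref{le:linear}, $[\nabla U_k]_{1/2,B_1}\le C$ for $k=-1,0$. For these $k$ and small $\sigma$, estimate \eqref{eq:morrey} with $s=\rho^2$ gives $\int_{B_1}e(U_k)\le C\sigma^{2n}$. By interpolation,
\[
|\nabla U_{-1}|+|\nabla U_0|\le m(\sigma)\qquad\text{in }B_{1/2},
\]
where $m(\sigma)$ depends only on $\sigma,n,N$ and tends to $0$ with $\sigma$.

Test \eqref{eq:heat}, for $k=0$, with a standard mollifier supported in $B_{\sqrt{\tau'}}$. The corresponding average of $\delta_0$ is bounded by $C\sqrt{\tau'}\,m(\sigma)+C\tau'$, and it differs from $\delta_0(0)$ by at most $\sqrt{\tau'}\,m(\sigma)$. Hence $1=q_0(0)\le C(m(\sigma)+\sigma)$. We fix $\sigma$ so small that this is impossible, and the claim follows.

In the original variables we have shown that $q\le8$ in $Q_{1/2}$. The H\"older bound now follows from \eqref{eq:heat} and Lemma \ref{le:linear}, rescaled by the factor $\frac18$.
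\end{proof}

\section{Passage to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v_\tau(t):=\delta_{\lceil t/\tau\rceil}/\tau$ for $t>0$. By \eqref{eq:energy}, $\phi(u(t))\le\phi(u_0)$ and $v_\tau\rightharpoonup\partial_tu$ in $L^2(\Omega\times(0,+\infty))$. Since $U_1\to u_0$ in $L^2$ and $\phi(U_1)\le\phi(u_0)$, we also have
\begin{equation}\label{eq:first}
U_1\to u_0\quad\text{strongly in }H^1\text{ as }\tau\downarrow0 .
\end{equation}

\medskip\noindent\emph{The energy measures.}
Let $\zeta\in C^1_c(\Omega)$ and $k\ge2$. Apply Lemma \ref{le:local} to $u=U_k$ and $w=u^-=U_{k-1}$, with the parameters \eqref{eq:par} for $h=\tau$. The first term on the right of \eqref{eq:local} is at most
\[
\frac1{4\tau}\int\zeta^2|\delta_k|^2+8\tau\int|\nabla\zeta|^2e(U_{k-1}).
\]
For small $\tau$, the other two are estimated by \eqref{eq:split} and Lemma \ref{le:micro}\ref{it:c}, summed over a covering of the support of $\zeta$. We obtain
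\begin{equation}\label{eq:dlei}
\begin{aligned}
\int\zeta^2\Big(e(U_k)-e(U_{k-1})+\frac{|\delta_k|^2}{4\tau}\Big)\le{}&8\tau\int|\nabla\zeta|^2e(U_{k-1})\\
&+C_\zeta\,\tau^\beta\Big(\frac{\|\delta_k\|^2}\tau+\tau\phi(u_0)\Big).
\end{aligned}
\end{equation}
By \eqref{eq:energy}, the sum of the last terms over $k\le T/\tau$ tends to $0$ for every $T$. In particular the functions $t\mapsto\int\zeta^2e(\Ut(t))$ have uniformly bounded variation on bounded intervals.

Helly's theorem and a diagonal argument over a countable family of $\zeta$ provide a subsequence along which $e(\Ut(t))\,dx\rightharpoonup\mu_t$ for every $t\ge0$. We have $\mu_t(\Omega)\le\phi(u_0)$, and $\mu_t\ge e(u(t))\,dx$ by lower semicontinuity. Summing \eqref{eq:dlei} and passing to the limit, with \eqref{eq:first} if $t_1=0$, gives the inequality in \ref{it:lei}.

\medskip\noindent\emph{Monotonicity.}
Use Corollary \ref{cor:mono} with $k=\lceil t_2/\tau\rceil$ and $k-j=\max\{1,\lceil t_1/\tau\rceil\}$. As $\tau\downarrow0$ we have $h\to0$, and $s_j\to s+t_2-t_1$ by \eqref{eq:sj}. This proves \ref{it:mono}, again with \eqref{eq:first} if $t_1=0$.

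\medskip\noindent\emph{The regular set.}
The measures $e(\Ut)\,dx\,dt$ converge weakly to $\mu:=\mu_t\,dt$. Let $\Sigma$ be the set of all $z\in\Omega\times(0,+\infty)$ such that
\begin{equation}\label{eq:Sigma}
\mu\big(\overline Q_{10r}(z)\big)\ge\eps_0r^n\qquad\text{whenever }\overline Q_{10r}(z)\subset\Omega\times(0,+\infty).
\end{equation}
It is relatively closed. If $z\notin\Sigma$, then Theorem \ref{thm:eps} applies at $z$ with a fixed $r$ for all small $\tau$. Together with the convergence in $L^2$, which is locally uniform in time, it shows that $\Ut\to u$ and $\nabla\Ut\to\nabla u$ uniformly near $z$. Thus $\mu_t=e(u(t))\,dx$ on $\Omega\setminus\Sigma_t$, which completes \ref{it:lei}.

We may now pass to the limit in \eqref{eq:EL} outside $\Sigma$. The right-hand side converges weakly to $\pi_u\partial_tu=\partial_tu$. So $u$ solves \eqref{eq:HF} outside $\Sigma$ and has a locally bounded gradient there. Linear parabolic $L^p$ and Schauder estimates show that it is smooth there.

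\medskip\noindent\emph{The size of $\Sigma$.}
Let $K\subset\Sigma\cap(\Omega\times(0,t))$ be compact. For small $\rho$, choose a maximal disjoint family of cylinders $\overline Q_\rho(z_i)$ with $z_i\in K$. The cylinders $\overline Q_{2\rho}(z_i)$ cover $K$, and by \eqref{eq:Sigma} their number is at most $C\rho^{-n}t\,\phi(u_0)$. Hence $\mathscr P^n(K)\le Ct\,\phi(u_0)$.

If instead $K\subset\Sigma_t\times\{t\}$, all the cylinders lie in a time slab of width $2\rho^2$. Their number is then at most $C\rho^{2-n}\phi(u_0)$. Exhaustion by compact sets proves \ref{it:reg}.

\medskip\noindent\emph{The equation across $\Sigma$.}
For a.e.\ $t$ we have $\partial_tu(t)\in L^2(\Omega)$, and \eqref{eq:HF} holds in $\Omega\setminus\Sigma_t$. Let $\varphi\in C_c^\infty(\Omega;\R^L)$. The compact set $\Sigma_t\cap\operatorname{supp}\varphi$ has finite $\mathscr H^{n-2}$ measure, so it has zero $H^1$ capacity (see \cite[Section 4.7]{EG}; for $n=2$ it is a finite set). Thus there are Lipschitz functions $0\le\psi_i\le1$, equal to $1$ near this set, which tend to $0$ in $H^1$ and a.e.

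Test the equation at time $t$ with $(1-\psi_i)\varphi$ and let $i\to\infty$. Since $A(u)(\nabla u,\nabla u)\in L^1(\Omega)$, we obtain the equation tested with $\varphi$. Integration in time proves \ref{it:weak}.
\end{proof}

\section{Minimal solutions and reverse approximation}\label{sec:minimal}

We compare the selection made by the scheme with the selection of minimal solutions.

\paragraph{The generalized $\Lambda$-semiflow}
Let $N=S^m$ with $m\ge2$. Put $g(w):=\|\Delta w+|\nabla w|^2w\|$ if this distribution belongs to $L^2$, and $g(w):=+\infty$ otherwise. Fix $M>\phi(u_0)$ and let $\SS_M:=\{w\in\SS\ |\ \phi(w)\le M\}$.

Both $\phi$ and $g$ are lower semicontinuous on the compact metric space $\SS_M$. For $g$ this is because, for $f\in L^2$ with $f\cdot w=0$, the equation $\Delta w+|\nabla w|^2w=f$ is equivalent to $\operatorname{div}(w\wedge\nabla w)=w\wedge f$, which is stable under weak convergence.

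Following \cite{Fl}, let $\UU(\phi,g)$ be the family of locally absolutely continuous curves $u$ in $\SS_M$ with
\[
\phi(u(s))-\phi(u(t))\ge\frac12\int_s^t\big(g^2(u(r))+|u'|^2(r)\big)\,dr\qquad(0\le s\le t).
\]
If $u_0$ is weakly harmonic, that is, if $g(u_0)=0$, then the constant curve $u_0$ belongs to $\UU(\phi,g)$. By \cite[Theorem 5.8]{Fl}, $\UU(\phi,g)$ is then a generalized $\Lambda$-semiflow. The constant curve is a minimal solution in the sense of \cite[Definition 3.6]{Fl}, since no other solution has its range in $\{u_0\}$.

\paragraph{Perturbed schemes}
A map $w\in\SS$ is called \emph{stationary} if
\[
\mathcal V(w,Y):=\int_\Omega\sum_{i,j}\big(\partial_iw\cdot\partial_jw-e(w)\delta_{ij}\big)\partial_iY_j=0\qquad\text{for all }Y\in C_c^\infty(\Omega;\R^n).
\]
The use of this condition to exclude constant solutions goes back to \cite{Co}; see also \cite{BCGS}. It survives the perturbations allowed in \cite{DG,FS}.

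\begin{proposition}\label{prop:reverse}
Let $\psi_\tau:\SS\to\R$ satisfy $\ell_\tau:=\Lip[\psi_\tau]\to0$ with respect to the $L^2$ distance. Let $\Ut$ be discrete solutions of \eqref{eq:MM}, posed in $\SS$ or in $\SS_M$, with $\phi+\psi_\tau$ in place of $\phi$. If $\Ut(T)\to u_0$ for some $T>0$ along a sequence $\tau\downarrow0$, then $u_0$ is stationary.
\end{proposition}

\begin{proof}
The space $\SS$ is bounded. So, uniformly in $k$,
\[
\phi(U_k)+\sum_{i=1}^k\frac{\|\delta_i\|^2}{2\tau}\le\phi(u_0)+o(1).
\]
For $k=\lceil T/\tau\rceil$, the lower semicontinuity of $\phi$ shows that the sum tends to $0$. Hence we can choose $1\le k\le\lceil T/\tau\rceil$, depending on $\tau$, with $\|\delta_k\|/\tau\to0$. For this choice $U_k\to u_0$ in $L^2$ and $\limsup\phi(U_k)\le\phi(u_0)$, so $U_k\to u_0$ strongly in $H^1$.

Let $\Phi_t$ be the flow of $Y$. For small $\tau$ and then small $|t|$, the map $U_k\circ\Phi_t$ belongs to $\SS_M$, and $\|U_k\circ\Phi_t-U_k\|\le C_Y|t|\,\|\nabla U_k\|$. Comparing it with $U_k$ and letting $t\to0$ from both sides gives
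\[
|\mathcal V(U_k,Y)|=\Big|\frac d{dt}\Big|_{t=0}\phi(U_k\circ\Phi_t)\Big|\le C_Y\Big(\frac{\|\delta_k\|}\tau+\ell_\tau\Big)\|\nabla U_k\|\longrightarrow0 .
\]
By the strong convergence, $\mathcal V(u_0,Y)=0$.
\end{proof}

\begin{example}\label{ex:Riv}\upshape
Let $\Omega$ be the unit ball of $\R^3$, let $N=S^2$, and let $u_0$ be one of Rivi\`ere's weakly harmonic maps which are discontinuous everywhere \cite{Ri}. It is not stationary, because stationary weakly harmonic maps into spheres are smooth outside a closed negligible set \cite{Ev}.

The constant curve $u_0$ is a minimal solution in $\UU(\phi,g)$. By Proposition \ref{prop:reverse}, it is not a limit of any scheme with perturbations of vanishing Lipschitz constant. So the reverse approximation of minimal solutions proved in \cite{FS} does not extend to all the gradient flows considered in \cite[Section 5]{Fl}.

By Theorem \ref{thm:main}, every generalized minimizing movement starting from $u_0$ is, at each positive time, smooth outside a closed set of finite length. In particular it leaves $u_0$ at once and never returns.
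\end{example}

\end{document}
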